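\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,mathtools,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sy}{\mathcal S}
\newcommand{\W}{\mathcal W}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\begin{abstract}
We study the recovery of the density and the stiffness tensor, both depending on space and time, in the three-dimensional elastic wave equation. We prove that Cauchy data determine every isotropic medium among isotropic media, and a generic fully anisotropic medium among all media whose fastest wave speed is simple. If the medium evolves from a known static state, isotropic or analytic, the lateral Dirichlet-to-Neumann map is enough. There is no smallness assumption and no condition on the rays. The proof uses only first arrivals of pressure waves.
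\end{abstract}

\title{Global uniqueness for time-dependent elastic media}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The inverse problem of elastodynamics is to find the density $\rho$ and the stiffness tensor $C$ of a body from boundary measurements of waves. We study it for bodies whose properties change with time. The operator is
\[
Pu=\partial_t(\rho\,\partial_tu)-\dv(C\nabla u),\qquad u\colon\R^{1+3}\to\R^3,
\]
and the unknowns are $22$ functions of $z=(t,x)$, all in its principal part.

Our main result, Theorem~\ref{thm_main}, is global uniqueness for this problem. The two media need not be close to each other or to a homogeneous one. Rays may be trapped or form caustics, and the two shear speeds may cross in an arbitrary way.

We write $\nabla$ for the gradient in $x$ and $d$ for the differential in $z$. Let $\Sy$ be the $21$-dimensional space of real tensors with $c_{ijkl}=c_{jikl}=c_{klij}$, acting on matrices by $(cS)_{ij}=c_{ijkl}S_{kl}$. The \emph{Christoffel matrix} of $c$ is the symmetric matrix given by $\Gamma_c(\xi)e=c(e\otimes\xi)\xi$. We abbreviate $\Gamma=\Gamma_C$.

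\begin{assumption}[Media]\label{ass_media}
A \emph{medium} is a smooth map $(\rho,C)\colon\R^{1+3}\to\R\times\Sy$, bounded with all its derivatives, such that $\rho$ is uniformly positive and $C$ is uniformly positive definite on symmetric matrices. We also require that the largest eigenvalue of $\Gamma(z,\xi)$ is simple for all $z$ and all $\xi\in\R^3\setminus0$.
\end{assumption}

The last requirement says that pressure waves are strictly faster than shear waves. We call $c\in\Sy$ \emph{irreducible} if the polynomial $\det(\Gamma_c(\xi)-\omega^2I)$ is irreducible in $\C[\omega,\xi]$. We compare two media $(\rho_j,C_j)$, $j=1,2$, and set
\[
X=(\rho_1-\rho_2,\ C_1-C_2).
\]

\begin{assumption}[Isotropic or irreducible]\label{ass_class}
Each $z\in\supp X$ satisfies one of the following.
\begin{enumerate}[label=(\alph*)]
\item Both media are isotropic near $z$.
\item The tensor $C_1(z)$ is irreducible.
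\end{enumerate}
\end{assumption}

This holds for any two isotropic media. When $X$ has compact support, it also holds for a generic first medium and an arbitrary second one, see Section~\ref{sec_examples}.

We begin with two consequences of the main result. Let $M\subset\R^{1+3}$ be a bounded open set with smooth boundary and outer normal $(n_0,n)$. The Cauchy data set of the $j$th medium is
\[
\mathcal C_j=\bigl\{\bigl(u,\ n_0\rho_j\partial_tu-(C_j\nabla u)n\bigr)\big|_{\partial M}:\ u\in C^\infty(\overline M),\ P_ju=0\bigr\}.
\]

\begin{theorem}\label{thm_cauchy}
Let two media agree outside $M$ and satisfy Assumption~\ref{ass_class}. If $\mathcal C_1\subset\mathcal C_2$, then $\rho_1=\rho_2$ and $C_1=C_2$.
\end{theorem}

In the second consequence, a body is known up to time $0$, then changes, and is monitored from its surface. Let $\Omega\subset\R^3$ be a bounded open set with smooth boundary and outer normal $n$. For $h\in C_c^\infty(\R\times\partial\Omega)$, let $u$ solve $P_ju=0$ in $\R\times\Omega$ with boundary value $h$ and $u=0$ for $t\ll0$. The Dirichlet-to-Neumann map is $\Lambda_jh=(C_j\nabla u)n|_{\R\times\partial\Omega}$.

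\begin{theorem}\label{thm_dn}
Let two media agree outside $(0,\infty)\times\Omega$ and satisfy Assumption~\ref{ass_class}. Suppose that for $t\le0$ and $x$ near $\overline\Omega$ they are independent of $t$, and either isotropic or real analytic. If $\Lambda_1=\Lambda_2$, then $\rho_1=\rho_2$ and $C_1=C_2$.
\end{theorem}

\subsection{The main uniqueness result}

For a compactly supported distribution $F$, let $u_j^F$ be the solution of $P_ju=F$ in $\R^{1+3}$ that vanishes for $t\ll0$. By the standard theory it exists, is unique, depends continuously on $F$, and is smooth if $F$ is.

\begin{theorem}\label{thm_main}
Let $O\subset\R^3$ be a nonempty open set and let $T\in\R$. Let two media agree on $\R\times O$ and for $t\ge T$, and satisfy Assumption~\ref{ass_class}. If
\[
u_1^F=u_2^F\quad\text{in }\{t>T\}\qquad\text{for all }F\in C_c^\infty(\R\times O),
\]
then $\rho_1=\rho_2$ and $C_1=C_2$ in $\R^{1+3}$.
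\end{theorem}

The proof rests on the idea of Filippas and Oksanen \cite{FO}. One sends a progressive wave along each leaf of a characteristic foliation, and estimates the difference of two waves behind the leaf by an energy inequality with an exponential weight in time. The transport equations on the leaves then return the unknown, and the error is absorbed after integration over the leaves.

This requires waves that vanish ahead of their fronts. In an elastic medium we can ensure that only for pressure waves, since a shear wave generates pressure waves that overtake it. We show that pressure waves are enough. Their transport equations are vector valued, and the components orthogonal to the polarization record the shear waves emitted by the front. When all components are kept, finitely many foliations give an overdetermined elliptic system for the whole of $X$. We need these foliations only near one point, the latest point of $\supp X$ for a suitable time function, and there they always exist.

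\begin{remark}[Scope]
In all three theorems the media agree during some period of time. They therefore say nothing on the recovery of an unknown time-independent anisotropic medium. Tensors that are neither isotropic nor irreducible, such as transversely isotropic ones, are not covered either.
\end{remark}

\subsection{Examples}\label{sec_examples}

\subsubsection{Isotropic media}
Here $CS=\lambda(\tr S)I+\mu(S+S^T)$, with $\mu$ and $3\lambda+2\mu$ uniformly positive. The eigenvalues of $\Gamma(\xi)$ are $(\lambda+2\mu)|\xi|^2$, which is the largest and is simple, and $\mu|\xi|^2$. So $\rho,\lambda,\mu$ are determined with no further restriction.

\subsubsection{Generic anisotropic media}
Let $\Sy_+\subset\Sy$ be the open set of positive definite tensors whose Christoffel matrices have a simple largest eigenvalue for all real $\xi\ne0$. A generic tensor is irreducible by \cite{HILV}. For tensor \emph{fields} we need the following stronger fact, proved in Appendix~\ref{ap_generic}.

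\begin{proposition}\label{prop_generic}
The reducible tensors form a relatively closed semialgebraic subset of $\Sy_+$ of codimension at least $5$. Consequently, the fields that are irreducible at every point are open and dense in $C^\infty(\overline M;\Sy_+)$.
\end{proposition}

\subsubsection{Perturbations hidden from pressure waves}
A method based on pressure waves needs some condition like Assumption~\ref{ass_class}. For $h\in C_c^\infty(\R^{1+3})$ let
\[
c_{ijkl}=(\epsilon_{ika}\epsilon_{jlb}+\epsilon_{ila}\epsilon_{jkb})\,\partial_a\partial_bh,
\]
where $\epsilon$ is the alternating symbol. Then $c\in\Sy$ and $\dv(c\nabla u)=0$ whenever $u$ is a gradient. Adding a small $c$ of this form to a homogeneous isotropic medium changes none of its pressure waves.

\subsection{Previous literature}

The results on elastic media that we know of concern time-independent coefficients. In the isotropic case the wave speeds were recovered by Rachele \cite{Rac} for simple metrics, and by Stefanov, Uhlmann and Vasy \cite{SUV} under a convex foliation condition; see \cite{Bha} for the density. A solution of the static isotropic problem was recently announced in \cite{OAI}, and the fixed-frequency and finite-time problems are treated in \cite{DDDZ}. In the anisotropic case there are results for piecewise analytic or piecewise constant media \cite{HNZ,CNO}, for some parameters of transversely isotropic media \cite{HUV}, and for the boundary values of a generic tensor \cite{ISSW}. Closest to our work is \cite{LMOSZ}. It solves the problem linearized at a homogeneous isotropic medium, by deriving differential equations for the perturbation from progressive wave expansions. The observation that a piece of the pressure sheet of an irreducible slowness surface determines the shear sheets is due to de Hoop, Ilmavirta, Lassas and V\'arilly-Alvarado \cite{HILV}. We apply the same continuation to the transport equations.

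Time-dependent principal coefficients have been recovered for scalar wave equations. The Boundary Control method does this under analyticity in time \cite{Esk}, and a speed with a separate temporal factor is recovered in \cite{CJLT}. For smooth metrics, a conformal factor is determined under curvature bounds \cite{AFO}. Oksanen, Rakesh and Salo determine the whole metric when one of the two metrics is the Minkowski metric \cite{ORS1} or is close to it \cite{ORS2}. We know of no earlier uniqueness theorem for time-dependent elastic coefficients, even isotropic ones.

The method descends from that of Bukhgeim and Klibanov \cite{BK}. It was adapted to plane waves by Rakesh and Salo \cite{RS}, and to time-dependent lower order terms by Krishnan, Rakesh and Senapati \cite{KRS}. In \cite{FO} it gives Lipschitz stability for a potential on a known spacetime that is globally foliated by null cones. We also borrow three devices. Waves with different fronts are compared through a smooth extension of the amplitude, as in \cite{ORS2}. Unique continuation at large times converts lateral data into final data, as in \cite{ORS1}. Caustics are avoided by using earliest arrivals, which is familiar from nonlinear problems \cite{KLU}.

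\subsection{Plan of the paper}

Section~\ref{sec_waves} constructs the waves. Section~\ref{sec_carleman} contains two weighted estimates, one for the waves and one for the coefficients. The three theorems are proved in Section~\ref{sec_proofs}, and Proposition~\ref{prop_generic} in Appendix~\ref{ap_generic}.

\section{Progressive wave representation}\label{sec_waves}

In this section one medium is fixed. Let $H(z,\xi)$ be the square root of the largest eigenvalue of $\rho^{-1}\Gamma(z,\xi)$. It is smooth for $\xi\ne0$. It is a norm in $\xi$, being the maximum over unit vectors $e$ of the norms $(\rho^{-1}e\cdot\Gamma(z,\xi)e)^{1/2}$.

\subsection{The energy identity}

The source below contains a time derivative, because we will have no control of $\partial_t(\rho_1-\rho_2)$.

\begin{lemma}\label{lem_energy}
Let $w,G_0,G_1$ be smooth and real, with $Pw=\partial_tG_0+G_1$ in an open set, and put $\pi=\partial_tw-\rho^{-1}G_0$. There are a function $E$, comparable to $|w|^2+|\nabla w|^2+|\pi|^2$, and a vector field $J$, such that
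\[
|J\cdot\xi|\le H(z,\xi)E\quad(\xi\in\R^3),\qquad
|\partial_tE-\dv J|\lesssim E+|G_0|^2+|\nabla G_0|^2+|G_1|^2 .
\]
\end{lemma}

\begin{proof}
We add the usual null Lagrangian. Let $\tilde CS=CS+\varepsilon((\tr S)I-S^T)$. For small $\varepsilon>0$ the map $\tilde C$ is symmetric and positive definite on all matrices. It defines the same $P$ and the same $\Gamma$ as $C$. Set
\[
E=\tfrac12\bigl(\rho|\pi|^2+\tilde C\nabla w:\nabla w+|w|^2\bigr),\qquad J=(\tilde C\nabla w)^T\pi .
\]
By the Cauchy--Schwarz inequality,
\[
|J\cdot\xi|=|\tilde C\nabla w:(\pi\otimes\xi)|\le(\tilde C\nabla w:\nabla w)^{1/2}(\pi\cdot\Gamma(\xi)\pi)^{1/2}\le HE .
\]
Since $\partial_t(\rho\pi)-\dv(\tilde C\nabla w)=G_1$, we also have
\[
\partial_tE-\dv J=\pi\cdot G_1+\tilde C\nabla w:\nabla(\rho^{-1}G_0)+\rho^{-1}w\cdot G_0+O(E).\qedhere
\]
\end{proof}

\subsection{First arrival fronts}

Let $V(z)$ be the unit ball of the norm dual to $H(z,\cdot)$. For $\xi\ne0$, the only maximum point of $v\mapsto v\cdot\xi$ on $V(z)$ is $\partial_\xi H(z,\xi)$. A \emph{causal curve} is a trajectory of the control system
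\[
\dot x=s\,\partial_\xi H(t,x,\zeta),\qquad (s,\zeta)\in[0,1]\times S^2,
\]
whose set of velocities is $V(t,x)$. A \emph{ray} is a solution of
\[
\dot x=-\partial_\xi H(t,x,\xi),\qquad\dot\xi=\partial_xH(t,x,\xi),\qquad\xi\ne0 .
\]
Rays are causal. Their flow preserves the form $\xi\cdot dx$, because $H$ is homogeneous of degree one.

Fix $t_1$. For $z=(t,x)$ with $t\ge t_1$, let $D(z)=D(z;t_1)$ be the set of $y$ such that a causal curve joins $(t_1,y)$ to $z$. It is compact, since the sets $V$ are convex \cite[Section 7.1]{CS}. By Gr\"onwall's inequality it is locally Lipschitz in $(z,t_1)$ for the Hausdorff distance. The \emph{optical function} of $g\in C^\infty(\R^3)$ is
\[
f(z)=\max_{y\in D(z)}g(y).
\]
It is locally Lipschitz and nondecreasing along causal curves. Hence
\begin{equation}\label{eq_super}
\partial_tf\ge H(z,\nabla f)\qquad\text{almost everywhere}.
\end{equation}
Pontryagin's maximum principle \cite[Section 7.3]{CS} takes the following form here. If the maximum defining $f(z)$ is attained at $y$ and $\nabla g(y)\ne0$, then the ray with data $(y,\nabla g(y))$ at time $t_1$ passes through $z$.

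\begin{lemma}\label{lem_support}
If $F$ is a distribution with compact support in $\{t>t_1,\ f\ge\tau\}$, then $u^F$ is supported in the same set.
\end{lemma}

\begin{proof}
By mollification and continuity of $f$ we may assume that $F$ is smooth. Apply Lemma~\ref{lem_energy} to $w=u^F$ with $G_0=0$, and let $I(t)=\int(\tau-f)_+E\,dx$. By \eqref{eq_super},
\[
I'(t)=\int_{\{f<\tau\}}(\nabla f\cdot J-E\,\partial_tf)\,dx+O(I(t))\lesssim I(t).
\]
As $I(t_1)=0$, we get $I=0$.
\end{proof}

The next lemma gives smooth foliations near a point $z_0$. Its hypothesis says that a ball of radius $R$ touches $D(z_0)$ from outside.

\begin{lemma}\label{lem_regular}
Let $z_0=(t_0,x_0)$ with $t_0>t_1$. Suppose that $y_0\in D(z_0)$, a unit vector $\nu$ and $R>0$ satisfy
\begin{equation}\label{eq_ball}
\nu\cdot(y-y_0)\le\frac{|y-y_0|^2}{2R}\qquad\text{for all }y\in D(z_0).
\end{equation}
Let $f_\theta$ be the optical function of $g_\theta(y)=\theta\cdot(y-y_0)-|y-y_0|^2/R$. Let $\mathsf x(t,y,\theta)$ be the position of the ray with data $(y,\nabla g_\theta(y))$ at time $t_1$.
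\begin{enumerate}[label=(\alph*),leftmargin=*]
\item We have $\mathsf x(t_0,y_0,\nu)=x_0$.
\item There are $t_2>t_0$ and a ball $\mathcal Y$ centred at $y_0$ such that, for $\theta$ near $\nu$, the map $(t,y)\mapsto(t,\mathsf x(t,y,\theta))$ is a diffeomorphism from $[t_1,t_2]\times\mathcal Y$ onto a tube on which $f_\theta(t,\mathsf x)=g_\theta(y)$. On this tube $f_\theta$ is smooth and $\partial_tf_\theta=H(z,\nabla f_\theta)>0$.
\item As $\theta$ runs over any neighbourhood of $\nu$, the vectors $\nabla f_\theta(z_0)$ cover a nonempty open set.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) By \eqref{eq_ball}, $y_0$ is the only maximum point of $g_\nu$ on $D(z_0)$. Apply the maximum principle.

(b) Let $z=(t,x)$, $t_1\le t\le t_0$, be a point of the ray in (a), with covector $\xi$. Then $y_0\in D(z)\subset D(z_0)$, so $y_0$ is also the only maximum point of $g_\nu$ on $D(z)$.

We claim that $\partial_y\mathsf x(t,y_0,\nu)$ is invertible. Suppose that it annihilates $k$, and let $\xi'$ be the corresponding variation of the covector at time $t$. Let $(y(s),\eta(s))$ be the data at time $t_1$ of the ray through $(x,\xi+s\xi')$. Then
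\[
y(s)\in D(z),\qquad y'(0)=k,\qquad\eta'(0)=-2k/R,\qquad\eta(s)\cdot y'(s)=0,
\]
the last identity by invariance of $\xi\cdot dx$. It gives $\nu\cdot k=0$ and, after differentiation, $\nu\cdot y''(0)=2|k|^2/R$. But \eqref{eq_ball} gives $\nu\cdot y''(0)\le|k|^2/R$. Thus $k=0$.

Now let $(t,x)$ be near this segment of the ray and $\theta$ near $\nu$. By continuity, all maximum points of $g_\theta$ on $D(t,x)$ are near $y_0$. They solve $\mathsf x(t,y,\theta)=x$ by the maximum principle, and this equation has only one solution near $y_0$. So $f_\theta$ is the solution of the eikonal equation given by the method of characteristics, and $\nabla f_\theta$ is the covector of the ray.

(c) Let $\xi$ be near $\nabla f_\nu(z_0)$, and let $(y,\eta)$ be the data at time $t_1$ of the ray through $(z_0,\xi)$. For $\theta=\eta+2(y-y_0)/R$ we have $\nabla g_\theta(y)=\eta$. Hence $\nabla f_\theta(z_0)=\xi$.
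\end{proof}

\subsection{The progressive wave expansion}

For a smooth function $f$ with $df=(\omega,\eta)\ne0$, a smooth amplitude $a$ and $G\in\mathcal D'(\R)$, the product rule gives
\begin{equation}\label{eq_key}
P\bigl(a\,G(f-\tau)\bigr)=(Aa)\,G''(f-\tau)+(La)\,G'(f-\tau)+(Pa)\,G(f-\tau),
\end{equation}
where
\[
A=\rho\omega^2I-\Gamma(\eta),\qquad
La=\rho\omega\,\partial_ta+\partial_t(\rho\omega a)-(C\nabla a)\eta-\dv\bigl(C(a\otimes\eta)\bigr).
\]

\begin{proposition}\label{prop_wave}
In the setting of Lemma~\ref{lem_regular}, let $\mathcal O$ be a neighbourhood of $(t_1,y_0)$, and let $f=f_\theta$ with $\theta$ close enough to $\nu$. There are distributions $F_\tau$, $\tau\in\R$, with compact support in $\mathcal O\cap\{t>t_1,\ f\ge\tau\}$, a neighbourhood $B$ of $z_0$, and $U\in C^\infty(B\times\R)$, such that
\begin{equation}\label{eq_prog}
u^{F_\tau}=U(\cdot,\tau)\,\mathbf 1_{\{f>\tau\}}\ \text{ in }B,\qquad PU=0\ \text{ where }f\ge\tau .
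\end{equation}
The functions $a(z)=U(z,f(z))$ and $b(z)=-\partial_\tau U(z,f(z))$ satisfy in $B$
\begin{equation}\label{eq_transport}
\partial_tf=H(z,\nabla f)>0,\qquad a\ne0,\qquad Aa=0,\qquad La+Ab=0 .
\end{equation}
If two media agree in $\mathcal O$ and both satisfy the hypothesis of Lemma~\ref{lem_regular} with the same $z_0,t_1,y_0,\nu,R$, then the same sources can be used for both.
\end{proposition}

\begin{proof}
\textbf{1. The transport equations.}
On the tube of Lemma~\ref{lem_regular} we solve
\begin{equation}\label{eq_rec}
Aa_k+La_{k-1}+Pa_{k-2}=0,\qquad k\ge0,\qquad a_{-1}=a_{-2}=0 .
\end{equation}
The matrix $A$ is symmetric, and its kernel is spanned by a smooth unit vector $e$. If $e\cdot(La_{k-1}+Pa_{k-2})=0$, then \eqref{eq_rec} determines $a_k$ up to a multiple of $e$. We fix this multiple by requiring $e\cdot(La_k+Pa_{k-1})=0$. This is a linear ODE along the rays, because
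\[
e\cdot L(\alpha e)=2\rho\omega\,(\partial_t-\partial_\xi H\cdot\nabla)\alpha+(e\cdot Le)\alpha .
\]
At $t=t_1$ we prescribe $e\cdot a_k=0$ for $k\ge1$, and we take for $e\cdot a_0$ a cut-off with small support, equal to $1$ near $y_0$. All $a_k$ are then supported in one thinner tube, and $a_0(z_0)\ne0$ for $\theta$ near $\nu$.

\medskip\noindent
\textbf{2. The parametrix.}
Let $\chi_0\in C_c^\infty(\R)$ equal $1$ near $0$. By Borel's lemma, the series
\[
v(z,s)=\sum_{k\ge0}a_k(z)\frac{s^k}{k!}\chi_0(s/\varepsilon_k)
\]
converges in $C^\infty$ if $\varepsilon_k\to0$ fast enough. Let $R_\tau=v(z,f-\tau)\mathbf 1_{\{f>\tau\}}$ for $t_1\le t\le t_2$. By \eqref{eq_key} and \eqref{eq_rec}, $PR_\tau$ is smooth in $(z,\tau)$. It is supported in $\{f\ge\tau\}$.

\medskip\noindent
\textbf{3. The sources.}
Let $\chi_1(t)$ vanish near $t_1$ and equal $1$ for $t\ge t_1+\varepsilon$, and put $F_\tau=[P,\chi_1]R_\tau$. It is supported in $\mathcal O$ if $\varepsilon$ and the tube are small. For $t<t_2$, the difference $\chi_1R_\tau-u^{F_\tau}$ is the forward solution with source $\chi_1PR_\tau$. It is therefore smooth in $(z,\tau)$, and by Lemma~\ref{lem_support} it vanishes where $f<\tau$. This proves \eqref{eq_prog} and \eqref{eq_transport}, with $a=a_0$ and $b=a_1$.

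Finally, $F_\tau$ depends only on the medium near $(t_1,y_0)$, on the sign of $e$, on the cut-offs and on the $\varepsilon_k$. These choices can be made for two media at once.
\end{proof}

\section{The Carleman estimates}\label{sec_carleman}

\subsection{Setup}

For a smooth weight $\varphi$ and $\sigma\ge1$ we write $\|w\|_\sigma=\|e^{\sigma\varphi}w\|_{L^2(\R^{1+3})}$. The same norm over $Q_\tau=\{f>\tau\}$ is denoted by $\|w\|_{\sigma,\tau}$. Implied constants do not depend on $\sigma$ or $\tau$. The first estimate is the elastic counterpart of \cite[Theorem 3.1]{FO}.

\begin{theorem}\label{thm_energy}
Let $f,\varphi$ be smooth near a compact set $K$, with
\[
df\ne0,\qquad\partial_tf\ge H(z,\nabla f),\qquad\partial_t\varphi>H(z,\nabla\varphi)\qquad\text{on }K .
\]
Let $w,G_0,G_1$ be smooth and supported in $K$, with $Pw=\partial_tG_0+G_1$ in $Q_\tau$. Then, for large $\sigma$,
\[
\|(w,dw)\|_{\sigma,\tau}\lesssim\sigma^{-1/2}\|(\nabla G_0,G_1)\|_{\sigma,\tau}+\|G_0\|_{\sigma,\tau}.
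\]
\end{theorem}

The second estimate replaces the pointwise recovery formula for a potential in \cite{FO}. It concerns two media. A bar denotes a difference, so that $\bar f=f_1-f_2$ and $X=(\bar\rho,\bar C)$.

\begin{theorem}\label{thm_elliptic}
Let $z_0$ satisfy (a) or (b) of Assumption~\ref{ass_class}, and let $\nabla\varphi(z_0)\ne0$. Let $\W\subset\R^3\setminus0$ be a nonempty open set. For each $\eta\in\W$, let smooth solutions $(f_j,a_j,b_j)$ of \eqref{eq_transport} for the two media be given near $z_0$, with $\nabla f_1(z_0)=\eta$. Then there are a finite set $\W_0\subset\W$ and a ball $B$ centred at $z_0$ such that, for each fixed $\chi\in C_c^\infty(B)$,
\[
\|\chi\nabla X\|_\sigma+\sigma\|\chi X\|_\sigma\lesssim\sum_{\eta\in\W_0}\Bigl(\bigl\|(|\chi|+|d\chi|)(X,d\bar f)\bigr\|_\sigma+\|\chi(\bar a,d\bar a,\bar b)\|_\sigma\Bigr).
\]
\end{theorem}

\subsection{An algebraic lemma}

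Here $(\rho,C)=(\rho_1,C_1)(z_0)$. Let $\mathcal V$ be the space of isotropic tensors in case (a), and $\mathcal V=\Sy$ in case (b). The dot product is extended bilinearly to $\C^3$. For complex tensors with the symmetries of $\Sy$ we have
\begin{equation}\label{eq_sym}
e\cdot\Gamma_c(\eta)e=\eta\cdot\Gamma_c(e)\eta,\qquad\text{and}\qquad\Gamma_c\equiv0\ \Longrightarrow\ c=0 .
\end{equation}
The implication holds because a tensor that is antisymmetric in $(j,l)$ and symmetric in $(k,l)$ is zero.

Fix $\kappa\in\C^3\setminus0$ and put $N(\eta)=\kappa\cdot\partial_\eta\Gamma(\eta)$. Given $(\omega,\eta)$ and $e\ne0$ with $\Gamma(\eta)e=\rho\omega^2e$, consider the equations
\begin{align}
\Gamma_c(\eta)e-r\omega^2e+\alpha N(\eta)e-2\rho\omega\beta e&=0,\label{eq_1}\\
\Gamma_{c'}(\eta)e-r'\omega^2e+\beta N(\eta)e-2\rho\omega\gamma e&=0,\label{eq_2}\\
c(e\otimes\eta)\kappa+\alpha\Gamma(\kappa)e-(r'\omega+\rho\gamma)e&=0,\label{eq_3}
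\end{align}
where $c,c'\in\mathcal V\otimes\C$ and $r,r',\alpha,\beta,\gamma\in\C$. They will arise as the symbol of \eqref{eq_transport}.

\begin{lemma}\label{lem_algebra}
There is a finite nonempty set $\W_\kappa\subset\W$ with the following property. Let $r,c,r',c'$ be fixed, and suppose that \eqref{eq_1}--\eqref{eq_3} hold for each $\eta\in\W_\kappa$, with $\omega=H(\eta)$ and with $\alpha,\beta,\gamma$ depending on $\eta$. Then $r=0$, $c=0$, and all $\alpha,\beta$ vanish. In case (b), moreover, $c'=-\rho^{-1}r'C$.
\end{lemma}

\begin{proof}
Let $\W'$ be the open set of $\eta\in\W$ for which $N(\eta)e\notin\C e$, where $e$ is the eigenvector for $\omega=H(\eta)$. For $\eta\in\W'$, the quadruples $(r,c,r',c')$ for which \eqref{eq_1}--\eqref{eq_3} can be solved form a linear subspace. The intersection of all these subspaces is already the intersection of finitely many, and this defines $\W_\kappa$. If $r=0$ and $c=0$, then \eqref{eq_1} gives $\alpha=\beta=0$ on $\W'$. It is therefore enough to show that $\W'\ne\emptyset$, and to prove the claims on $r,c,c'$ when the equations are solvable for all $\eta\in\W'$.

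\medskip\noindent
\textbf{1. The isotropic case.}
We may take $e=\eta$, and $\omega$ is a constant multiple of $|\eta|$. Modulo $\C\eta$ we have $N(\eta)\eta=(\lambda+\mu)|\eta|^2\kappa$. So $\W'$ consists of the $\eta\in\W$ that are not parallel to $\kappa$. The components of \eqref{eq_1} and \eqref{eq_2} along $\kappa$ give $\alpha=\beta=0$. Then \eqref{eq_2} shows that $\gamma$ is a constant multiple of $|\eta|$. If $l,m$ are the Lam\'e parameters of $c$, equation \eqref{eq_3} reads
\[
l|\eta|^2\kappa+2m(\kappa\cdot\eta)\eta=\text{const}\cdot|\eta|\,\eta .
\]
Hence $l=0$. Since $|\eta|$ is not linear on any open set, $m=0$. Now \eqref{eq_1} gives $r=0$.

\medskip\noindent
\textbf{2. Continuation to the shear sheets.}
From now on $C$ is irreducible. Then
\[
Z=\{(\omega,\eta)\in\C^4:\det(\Gamma(\eta)-\rho\omega^2I)=0\}
\]
is an irreducible variety of dimension $3$. We say that a statement holds for \emph{generic} $\eta\in\R^3$ if it holds outside a proper algebraic subset. For generic $\eta$ there are six distinct points $(\pm\omega_i,\eta)\in Z$, $i=1,2,3$, with orthonormal eigenvectors $e_i$.

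A constructible subset of $Z$ is either contained in a proper subvariety or contains the complement of one, and a proper subvariety has dimension at most $2$. So a constructible condition either holds at all six points for generic $\eta$, or holds at none of them for generic $\eta$. By Chevalley's theorem this applies to the condition ``$N(\eta)e\in\C e$ for some eigenvector $e$'', and to the solvability of \eqref{eq_1}--\eqref{eq_3}.

Suppose that the first condition holds generically. Then $[\kappa\cdot\partial_\eta\Gamma(\eta),\Gamma(\eta)]=0$ for all $\eta$. Taking real or imaginary parts, we get the same identity with a real $k\ne0$ in place of $\kappa$. Differentiating it in the direction $k$ gives $[\Gamma(k),\Gamma(\eta)]=0$. The largest eigenvalue of $\Gamma(k)$ is simple, so its unit eigenvector $e_0$ is an eigenvector of every $\Gamma(\eta)$. Then $e_0\cdot\Gamma(\eta)e_0-\rho\omega^2$ divides the determinant, a contradiction.

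Thus, for generic $\eta$, no $e_i$ is an eigenvector of $N(\eta)$. In particular $\W'\ne\emptyset$. It follows that \eqref{eq_1}--\eqref{eq_3} are solvable at all six points for generic $\eta$.

\medskip\noindent
\textbf{3. Comparison of the six sheets.}
Fix a generic $\eta$, and write $\alpha_i^\pm,\beta_i^\pm,\gamma_i^\pm$ for the solutions at $(\pm\omega_i,\eta)$. For $k\ne i$, the product of \eqref{eq_1} with $e_k$ is
\[
e_k\cdot\Gamma_c(\eta)e_i+\alpha_i^\pm\,e_k\cdot N(\eta)e_i=0 .
\]
Both matrices are symmetric. So $\alpha_i^+=\alpha_i^-=\alpha_k^+=\alpha_k^-$ whenever $e_k\cdot N(\eta)e_i\ne0$. By Step 2, each of the three indices belongs to such a pair. Hence all six $\alpha_i^\pm$ equal one number $\alpha(\eta)$. In the same way, \eqref{eq_2} shows that all six $\beta_i^\pm$ are equal.

Subtracting \eqref{eq_1} at $-\omega_i$ from \eqref{eq_1} at $\omega_i$ now gives $\beta=0$. Then \eqref{eq_2} gives $\gamma_i^-=-\gamma_i^+$. So the last term of \eqref{eq_3} is odd in $\omega$ and the other terms are even, whence $r'\omega+\rho\gamma=0$. Inserting this in \eqref{eq_2} and using \eqref{eq_sym}, we find $c'=-\rho^{-1}r'C$. Since the $e_i$ form a basis, \eqref{eq_1} and \eqref{eq_3} become
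\begin{equation}\label{eq_static}
\Gamma_{\tilde c}(\eta)+\alpha(\eta)N(\eta)=0,\qquad c(e\otimes\eta)\kappa+\alpha(\eta)\Gamma(\kappa)e=0\quad\text{for all }e,
\end{equation}
where $\tilde c=c-\rho^{-1}rC$.

\medskip\noindent
\textbf{4. The elastic symmetries.}
Let $\kappa^*$ be the complex conjugate of $\kappa$. The symmetric part $S$ of $\kappa^*\otimes\kappa$ is real and nonzero, so $\kappa^*\cdot\Gamma(\kappa)\kappa^*=CS:S>0$. Thus $\Gamma(\kappa)\ne0$, and the second equation in \eqref{eq_static} shows that $\alpha(\eta)=\theta\cdot\eta$ for some $\theta\in\C^3$. Both equations then hold for all $\eta$.

By \eqref{eq_sym}, the first equation gives
\[
e\cdot\Gamma_{\tilde c}(\eta)e=-2(\theta\cdot\eta)\,\bigl(\eta\cdot\Gamma(e)\kappa\bigr),
\]
and the left side is symmetric in $e$ and $\eta$. Choose a real $e\ne0$ with $\theta\cdot e=0$; these are two real equations in $\R^3$. Exchanging $e$ and $\eta$ shows that the right side vanishes for all $\eta$. As $\Gamma(e)$ is positive definite, $\Gamma(e)\kappa\ne0$, and so $\theta=0$. Hence $\tilde c=0$. The second equation with $\eta=\kappa$ now reads $r\,\Gamma(\kappa)=0$. Therefore $r=0$ and $c=0$.
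\end{proof}

\subsection{Proof of the Carleman estimates}

\begin{proof}[Proof of Theorem~\ref{thm_energy}]
Take $E,J$ from Lemma~\ref{lem_energy}. By the divergence theorem,
\begin{multline*}
-\int_{Q_\tau}e^{2\sigma\varphi}(\partial_tE-\dv J)\,dz
=2\sigma\int_{Q_\tau}e^{2\sigma\varphi}(E\,\partial_t\varphi-J\cdot\nabla\varphi)\,dz\\
+\int_{\{f=\tau\}}e^{2\sigma\varphi}\,\frac{E\,\partial_tf-J\cdot\nabla f}{|df|}\,dS .
\end{multline*}
The integral over the leaf is nonnegative, and $E\,\partial_t\varphi-J\cdot\nabla\varphi\gtrsim E$ on $K$. For large $\sigma$ we obtain
\[
\sigma\int_{Q_\tau}e^{2\sigma\varphi}E\,dz\lesssim\|(G_0,\nabla G_0,G_1)\|_{\sigma,\tau}^2 .
\]
The estimate follows, since $|w|^2+|dw|^2\lesssim E+|G_0|^2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_elliptic}]
\textbf{1. A first order system.}
Fix $\kappa\in\C^3\setminus0$ and take $\W_\kappa$ from Lemma~\ref{lem_algebra}. Let $Y_j$ be the vector consisting of $\rho_j$, of $C_j\in\mathcal V$, and of the differentials $df_j=(\omega_j,\eta_j)$ of the phases indexed by $\W_\kappa$. For each phase, \eqref{eq_transport} gives
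\begin{equation}\label{eq_system}
\nabla(Aa)=0,\quad\partial_t(Aa)=0,\quad La+Ab=0,\quad\curl\eta=0,\quad\partial_t\eta=\nabla\omega .
\end{equation}
We regard these as equations for $Y$. They are linear in $dY$, and their coefficients and remaining terms are polynomials in $Y,a,da,b$. Subtracting the equations of the two media, we find near $z_0$
\[
\Bigl|\A_0\,\partial_t\bar Y+\sum_{l=1}^3\A_l\,\partial_l\bar Y\Bigr|\lesssim|\bar Y|+\sum_{\W_\kappa}|(\bar a,d\bar a,\bar b)|,
\]
where the matrices $\A_0(z),\dots,\A_3(z)$ are the coefficients for the first medium.

Let $y=(r,c,(\beta,q))$ and $y'=(r',c',(\gamma,q'))$ be complex vectors of the same shape as $Y$, and consider
\begin{equation}\label{eq_symbol}
\A_0y'+\sum_l\kappa_l\A_ly=0 .
\end{equation}
The rows coming from the last two equations in \eqref{eq_system} say that $q=\alpha\kappa$ for some $\alpha\in\C$, and that $q'=\beta\kappa$. The other rows are then \eqref{eq_1}, \eqref{eq_2} and \eqref{eq_3}, with $e=a_1$. By Lemma~\ref{lem_algebra}, equation \eqref{eq_symbol} at $z_0$ implies $y=0$.

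\medskip\noindent
\textbf{2. Elimination of the time derivatives.}
Setting $y=0$, we see that the kernel of $\A_0(z)$ is given by
\[
q'=0,\qquad\gamma=-\rho_1^{-1}r'\omega_1,\qquad\Gamma_{c'+\rho_1^{-1}r'C_1}(\eta_1)a_1=0\qquad\text{for each phase}.
\]
In case (a), $a_1$ is parallel to $\eta_1$, and the last condition is one linear equation, the same for all phases. So the kernel has dimension $2$ near $z_0$. In case (b) the kernel contains, at every $z$, the line on which $c'=-\rho_1^{-1}r'C_1$. It equals this line at $z_0$ by Lemma~\ref{lem_algebra}, and hence near $z_0$.

Thus $\A_0$ has constant rank, and the orthogonal projection $\Pi(z)$ onto the complement of its range is smooth. With $\B_l=\Pi\A_l$ we have
\begin{equation}\label{eq_spatial}
\Bigl|\sum_l\B_l\,\partial_l\bar Y\Bigr|\lesssim|\bar Y|+\sum_{\W_\kappa}|(\bar a,d\bar a,\bar b)| .
\end{equation}
By Step 1 the matrix $\sum_l\kappa_l\B_l(z_0)$ is injective. With the same $\B_l$, it stays injective when $\kappa$ is replaced by a nearby vector.

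\medskip\noindent
\textbf{3. End of the proof.}
Apply this to $\kappa=k+i\sigma\nabla\varphi(z_0)$, for $(k,\sigma)$ on the unit sphere of $\R^3\times\R$. These vectors are nonzero. By compactness there is a finite smooth partition of unity on the sphere such that, on the support of each member $\vartheta$, one system \eqref{eq_spatial} has an injective symbol at $z_0$. Let $\W_0$ be the union of the corresponding sets $\W_\kappa$.

Extend $\vartheta$ to be homogeneous of degree $0$, and let $\Theta=\vartheta(D_x,\sigma)$. Put
\[
\B_\sigma=\sum_l\B_l(z)(\partial_l-\sigma\partial_l\varphi),\qquad\|v\|_{(1)}=\|\nabla v\|_{L^2}+\sigma\|v\|_{L^2}.
\]
If the coefficients are frozen at $z_0$, Plancherel's theorem gives
\begin{equation}\label{eq_frozen}
\|\Theta v\|_{(1)}\lesssim\|\B_\sigma\Theta v\|_{L^2}.
\end{equation}
Choose a small ball $B$, and modify the coefficients of $\B_\sigma$ outside $B$ so that they are close to their values at $z_0$ everywhere, and constant far away. Then \eqref{eq_frozen} holds for the variable coefficients too. Since $|\partial_k^m\vartheta|\lesssim(|k|+\sigma)^{-|m|}$, the commutator $[\B_\sigma,\Theta]$ is bounded on $L^2$, uniformly in $\sigma\ge1$. Hence
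\[
\|\Theta v\|_{(1)}\lesssim\|\B_\sigma v\|_{L^2}+\|v\|_{L^2}.
\]
Take $v=e^{\sigma\varphi}\chi\bar Y$ and use \eqref{eq_spatial} on the right. On the left keep only the components $X$, which all the systems share. Summing over the partition bounds $\|e^{\sigma\varphi}\chi X\|_{(1)}$ by the right side of the asserted estimate, and the theorem follows.
\end{proof}

\section{Proof of the uniqueness results}\label{sec_proofs}

\subsection{Proof of Theorem~\ref{thm_main}}

We may assume that $O$ contains the ball $\{|x|\le R\}$. Suppose that $\supp X\ne\emptyset$.

\medskip\noindent
\textbf{1. The latest point of the support.}
Let $\psi=t-\varepsilon(1+|x|^2)^{1/2}$, with $\varepsilon>0$ so small that $H_j(z,\nabla\psi)<1$ everywhere for $j=1,2$. Since $\supp X\subset\{t\le T\}$, the function $\psi$ attains its maximum on $\supp X$ at a point $z_0=(t_0,x_0)$. We subtract a constant so that $\psi(z_0)=0$. As $x_0\notin O$, we have $\nabla\psi(z_0)\ne0$.

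Let $F\in C_c^\infty(\R\times O)$. In $\{\psi>0\}$ the function $w=u_1^F-u_2^F$ solves $P_1w=0$, and it vanishes outside the compact set $\{\psi\ge0,\ t\le T\}$. Multiply $w$ by a cut-off equal to $1$ near this set, and apply Theorem~\ref{thm_energy} with $f=\psi$ and $\varphi=t$. We obtain
\begin{equation}\label{eq_future}
u_1^F=u_2^F\qquad\text{in }\{\psi>0\}.
\end{equation}
By continuity, \eqref{eq_future} holds for all distributions $F$ with compact support in $\R\times O$.

\medskip\noindent
\textbf{2. Foliations for both media.}
For $t\ll0$ the set $D_1(z_0;t)\cup D_2(z_0;t)$ meets $\{|y|\le R\}$, because the speeds are bounded below. Let $t_1<t_0$ be the largest time at which it does, and let $y_0$ be a point of the intersection. By continuity in $t$, neither $D_1(z_0;t_1)$ nor $D_2(z_0;t_1)$ meets $\{|y|<R\}$. So both sets satisfy \eqref{eq_ball} with $\nu=-y_0/R$.

We claim that $y_0$ belongs to both. Say $y_0\in D_j(z_0;t_1)$, and let $k$ be the other index. Take the source $F_0$ of Proposition~\ref{prop_wave} for the medium $j$, with $\theta=\nu$ and $\tau=0$. Choose $\mathcal O\subset\R\times O$ so small that the optical functions $f_{1,\nu}$ and $f_{2,\nu}$ agree in $\mathcal O\cap\{t\ge t_1\}$. The points just after $z_0$ on the ray of Lemma~\ref{lem_regular}(a) lie in $\supp u_j^{F_0}$ and in $\{\psi>0\}$. By \eqref{eq_future} they lie in $\supp u_k^{F_0}$, and hence so does $z_0$. Lemma~\ref{lem_support} gives $f_{k,\nu}(z_0)\ge0$. But $g_\nu<0$ on $D_k(z_0;t_1)\setminus\{y_0\}$ by \eqref{eq_ball}. This proves the claim.

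Proposition~\ref{prop_wave} now applies to both media, with common sources, for every $\theta$ near $\nu$. We write $f_j,U_j,a_j,b_j$ for the resulting functions. By \eqref{eq_future},
\[
U_1\mathbf 1_{\{f_1>\tau\}}=U_2\mathbf 1_{\{f_2>\tau\}}
\]
for $z$ near $z_0$ with $\psi(z)>0$ and for $\tau\ne f_1(z),f_2(z)$. As functions of $\tau$, the two sides jump exactly at $f_1(z)$ and at $f_2(z)$. Therefore, near $z_0$,
\begin{equation}\label{eq_agree}
f_1=f_2\ \text{ where }\psi\ge0,\qquad U_1=U_2\ \text{ where }\psi\ge0,\ \tau\le f_1 .
\end{equation}
By Lemma~\ref{lem_regular}(c), the vectors $\nabla f_1(z_0)$ cover a nonempty open set $\W$.

Let $\varphi=\psi-|z-z_0|^2$, and take $\W_0$ and $B$ from Theorem~\ref{thm_elliptic}. We shrink $B$ as needed below. Let $0\le\chi\in C_c^\infty(B)$ equal $1$ near $z_0$. There is $\delta>0$ such that $\varphi\le-\delta$ on $\supp d\chi\cap\{\psi\le0\}$. By \eqref{eq_agree}, all terms below that contain a derivative of $\chi$ are supported in this set. Their weighted norms are thus $O(e^{-\delta\sigma})$. Put
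\[
\mathcal R=\sigma^{-1/2}\|\chi\nabla X\|_\sigma+\|\chi X\|_\sigma+e^{-\delta\sigma}.
\]
In the next two steps we fix one of the foliations indexed by $\W_0$, and $\sigma$ is large.

\medskip\noindent
\textbf{3. The phases.}
The function $H$ depends smoothly on $(\rho,C,\xi)$, and the triples $(\rho_j,C_j,\nabla f_j)$ coincide at $z_0$. Subtracting the eikonal equations gives
\[
(\partial_t-v\cdot\nabla)\bar f=\ell\cdot X\qquad\text{in }B,
\]
with smooth $v,\ell$ and $v(z_0)\in V_1(z_0)$. In particular $(\partial_t-v\cdot\nabla)\varphi\gtrsim1$ in a small $B$. Integrating $e^{2\sigma\varphi}(\partial_t-v\cdot\nabla)h^2$ by parts yields
\[
\sigma\|h\|_\sigma\lesssim\|(\partial_t-v\cdot\nabla)h\|_\sigma,\qquad h\in C_c^\infty(B).
\]
We apply this to $\chi\bar f$ and to $\chi\partial_l\bar f$, $l=1,2,3$, and absorb the terms containing $\nabla\bar f$. Since also $|\partial_t\bar f|\lesssim|\nabla\bar f|+|X|$, we get
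\begin{equation}\label{eq_phase}
\|\chi(\bar f,d\bar f)\|_\sigma\lesssim\mathcal R .
\end{equation}

\medskip\noindent
\textbf{4. The amplitudes.}
Let $w_k=\partial_\tau^k(U_1-U_2)$ for $k=0,1,2$, and $Q_\tau=\{f_1>\tau\}$. Here $\tau$ ranges over a bounded interval that contains $[f_1(z)-1,f_1(z)]$ for all $z\in B$. By \eqref{eq_prog}, $P_1\partial_\tau^kU_1=0$ in $Q_\tau$. The smooth function $P_2\partial_\tau^kU_2$ vanishes for $\tau\le f_2$, so it is $O(|\bar f|)$ in $Q_\tau$. Hence, in $Q_\tau$,
\[
P_1w_k=-\partial_t\bigl(\bar\rho\,\partial_t\partial_\tau^kU_2\bigr)+\dv\bigl(\bar C\,\nabla\partial_\tau^kU_2\bigr)+O(|\bar f|).
\]
Apply Theorem~\ref{thm_energy} to $\chi w_k$, with $G_0=-\chi\bar\rho\,\partial_t\partial_\tau^kU_2$. Together with \eqref{eq_phase} it gives
\[
\|\chi(w_k,dw_k)\|_{\sigma,\tau}\lesssim\mathcal R,\qquad k=0,1,2 .
\]
We square this and integrate over the leaves. For each $z$ we then use the inequality
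\[
|h(f_1(z))|^2\lesssim\int_{f_1(z)-1}^{f_1(z)}\bigl(|h|^2+|\partial_\tau h|^2\bigr)\,d\tau,\qquad h=(w_0,dw_0,w_1)(z,\cdot).
\]
The result is $\|\chi(w_0,dw_0,w_1)|_{\tau=f_1}\|_\sigma\lesssim\mathcal R$. Finally, the definition of $a_j,b_j$ and the smoothness of $U_2$ give
\[
|(\bar a,d\bar a,\bar b)|\lesssim\bigl|(w_0,dw_0,w_1)|_{\tau=f_1}\bigr|+|(\bar f,d\bar f)| .
\]
Therefore
\begin{equation}\label{eq_amp}
\|\chi(\bar a,d\bar a,\bar b)\|_\sigma\lesssim\mathcal R .
\end{equation}

\medskip\noindent
\textbf{5. Conclusion.}
Inserting \eqref{eq_phase} and \eqref{eq_amp} in Theorem~\ref{thm_elliptic}, we find
\[
\|\chi\nabla X\|_\sigma+\sigma\|\chi X\|_\sigma\lesssim\sigma^{-1/2}\|\chi\nabla X\|_\sigma+\|\chi X\|_\sigma+e^{-\delta\sigma}.
\]
For large $\sigma$ this gives $\|\chi X\|_\sigma\lesssim e^{-\delta\sigma}$. Letting $\sigma\to\infty$, we see that $\chi X=0$ on $\{\varphi>-\delta\}$. So $X$ vanishes near $z_0$, which contradicts $z_0\in\supp X$.\qed

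\subsection{Proof of Theorems~\ref{thm_cauchy} and \ref{thm_dn}}

Both proofs start with a gluing argument, as in \cite[Section 4.2]{FO}.

\begin{proof}[Proof of Theorem~\ref{thm_cauchy}]
Choose a ball $O$ such that $\R\times O$ does not meet $\overline M$, and let $F\in C_c^\infty(\R\times O)$. By assumption, some solution of $P_2u=0$ in $M$ has the same Cauchy data as $u_1^F$. Extend it by $u_1^F$ outside $M$. By Green's formula the extension solves $P_2u=F$ in the sense of distributions. It vanishes for $t\ll0$, so it equals $u_2^F$. Thus $u_1^F=u_2^F$ outside $M$, and Theorem~\ref{thm_main} applies with $T=\max_{\overline M}t$.
\end{proof}

For Theorem~\ref{thm_dn} we use the following unique continuation property. Let the coefficients be independent of $t$, and either smooth and isotropic or real analytic. Consider a smooth hypersurface whose conormal $(\omega,\xi)$ at a point satisfies $\Gamma(\xi)>\rho\omega^2I$. If a smooth solution of $Pw=0$ vanishes on one side of it, then $w$ vanishes near that point. This is due to Eller, Isakov, Nakamura and Tataru \cite{EINT} in the isotropic case, and it is Holmgren's theorem in the analytic case.

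\begin{proof}[Proof of Theorem~\ref{thm_dn}]
Let $O=\R^3\setminus\overline\Omega$ and $F\in C_c^\infty(\R\times O)$. By causality, $\Lambda_1$ and $\Lambda_2$ agree on all smooth boundary values that vanish for $t\ll0$. Gluing across $\R\times\partial\Omega$ as above gives $u_1^F=u_2^F$ on $\R\times O$.

Let $v_j^F$ solve $P_jv=F$ and vanish for $t\gg0$. As $P_j$ is formally self-adjoint, $\int v_j^F\cdot F'=\int F\cdot u_j^{F'}$ for all test functions $F'$. Hence $w=v_1^F-v_2^F$ is supported in $\R\times\overline\Omega$. It solves $P_1w=0$ for $t<0$.

Let $\overline\Omega\subset\{|x^1|<R\}$. We claim that $w=0$ for $t\le-T$ if $T$ is large, independently of $F$. Suppose that $w(t_*,\cdot)\ne0$ for some $t_*\le-T$, and maximize
\[
x^1-2R\,(t-t_*)^2/T^2
\]
over $\supp w\cap\{|t-t_*|\le T\}$. The maximum exceeds $-R$, so it is attained at a point with $|t-t_*|<T$. There $t<0$, and the level set has conormal $(\omega,(1,0,0))$ with $|\omega|\le4R/T$. For large $T$ this contradicts unique continuation.

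Thus $v_1^F=v_2^F$ for $t\le-T$. After the reflection $t\mapsto-t$, Theorem~\ref{thm_main} applies.
\end{proof}

\appendix

\section{Generic tensor fields are irreducible}\label{ap_generic}

\begin{proof}[Proof of Proposition~\ref{prop_generic}]
The reducible forms of degree six make up an algebraic set. So the set $\Sy_{\rm red}$ of reducible tensors in $\Sy_+$ is relatively closed and semialgebraic. We show that its dimension is at most $16$.

\medskip\noindent
\textbf{1. A polynomial eigenvalue.}
Let $C\in\Sy_{\rm red}$ and $p=\det(\Gamma(\xi)-\omega^2I)$. The largest eigenvalue $H(\xi)^2$ is even and real analytic on $\R^3\setminus0$. So exactly one irreducible factor $p_1$ of $p$ vanishes on $\{\omega=H(\xi)\}$. It is homogeneous, so $p_1(-\omega,\xi)$ vanishes there too and equals $\pm p_1$. Since $\omega$ does not divide $p$, the factor $p_1$ is even in $\omega$. Hence $p_1$ or $p/p_1$ is a multiple of $\omega^2-q(\xi)$, and this factor of $p$ is not repeated. Thus a real quadratic form $q(\xi)$ is an eigenvalue of $\Gamma(\xi)$, simple for generic $\xi$. It has an eigenvector $e(\xi)$ whose entries are coprime real homogeneous polynomials.

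If $e$ is constant, we may rotate it to $(1,0,0)$. Then $\Gamma_{12}\equiv\Gamma_{13}\equiv0$, and these are $11$ independent linear conditions on $C$. Such tensors form a set of dimension at most $10+2$.

\medskip\noindent
\textbf{2. Nonconstant eigenvectors.}
The pairs $(C,q)$ with nonconstant $e$ form a semialgebraic set. Let $(c,\dot q)$ be tangent to one of its strata. Differentiating $\det(\Gamma-qI)=0$ gives the polynomial identity
\[
e\cdot\Gamma_c(\xi)e=\dot q(\xi)\;e\cdot e .
\]
Let $e\odot\xi$ be the symmetric part of $e\otimes\xi$. The map $[\xi]\mapsto[e(\xi)\odot\xi]$ is defined outside a finite subset of $\mathbb{CP}^2$ and is at most two-to-one. Let $\mathcal K$ be the closure of the image of the curve $\{e\cdot e=0\}$. It is a projective curve, invariant under conjugation, and the quadratic form $S\mapsto cS:S$ vanishes on it.

Every point of $\mathcal K$ has the form $[e\odot\xi]$ with $e\ne0$ and $e\cdot e=0$. If such a matrix is real, then $\xi$ is a real multiple of the conjugate of $e$, so the trace is nonzero. A line invariant under conjugation contains a real point of trace zero. Therefore $\mathcal K$ is not a line.

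A projective curve other than a line imposes at least five independent conditions on quadratic forms. This is immediate if it contains two lines. Otherwise it has a component that projects onto an irreducible plane curve of degree at least two, and such a curve lies on at most one conic. So $c$ belongs to a subspace of dimension at most $16$. The projection $(C,q)\mapsto C$ thus has rank at most $16$ on each stratum, and $\dim\Sy_{\rm red}\le16$.

\medskip\noindent
\textbf{3. Tensor fields.}
Openness follows from the compactness of $\overline M$. Given a smooth field $C$, the set $\{c-C(z):c\in\Sy_{\rm red},\ z\in\overline M\}$ is a smooth image of a set of dimension at most $20$. It has measure zero in $\Sy$. So for almost every small constant tensor $c_0$, the field $C+c_0$ is irreducible at every point of $\overline M$.
\end{proof}

\begin{thebibliography}{LMOSZ26}

\bibitem[AFO22]{AFO} S. Alexakis, A. Feizmohammadi and L. Oksanen, Lorentzian Calder\'on problem under curvature bounds, \emph{Invent. Math.} 229 (2022).

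\bibitem[Bha18]{Bha} S. Bhattacharyya, Local uniqueness of the density from partial boundary data for isotropic elastodynamics, \emph{Inverse Problems} 34 (2018).

\bibitem[BK81]{BK} A. L. Bukhgeim and M. V. Klibanov, Global uniqueness of a class of multidimensional inverse problems, \emph{Soviet Math. Dokl.} 24 (1981).

\bibitem[CJLT26]{CJLT} L. Chen, Y. Jiang, H. Liu and L. Tao, Global recovery of Lorentzian principal geometry from the hyperbolic Dirichlet-to-Neumann map, arXiv:2608.29332.

\bibitem[CNO19]{CNO} C. I. C\^arstea, G. Nakamura and L. Oksanen, Uniqueness for the inverse boundary value problem of piecewise homogeneous anisotropic elasticity in the time domain, arXiv:1903.01178.

\bibitem[CS04]{CS} P. Cannarsa and C. Sinestrari, \emph{Semiconcave functions, Hamilton--Jacobi equations, and optimal control}, Birkh\"auser, 2004.

\bibitem[DDDZ26]{DDDZ} H. Diao, Y. Dong, U. Durdiev and W. Zhou, Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity, arXiv:2611.07642.

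\bibitem[EINT02]{EINT} M. Eller, V. Isakov, G. Nakamura and D. Tataru, Uniqueness and stability in the Cauchy problem for Maxwell and elasticity systems, in \emph{Nonlinear partial differential equations and their applications, Coll\`ege de France Seminar XIV}, North-Holland, 2002.

\bibitem[Esk07]{Esk} G. Eskin, Inverse hyperbolic problems with time-dependent coefficients, \emph{Comm. Partial Differential Equations} 32 (2007).

\bibitem[FO26]{FO} S. Filippas and L. Oksanen, Stability for a formally determined Lorentzian inverse problem, arXiv:2610.10413.

\bibitem[HILV23]{HILV} M. V. de Hoop, J. Ilmavirta, M. Lassas and A. V\'arilly-Alvarado, Reconstruction of anisotropic stiffness tensors from partial data around one polarization, arXiv:2307.03312.

\bibitem[HNZ18]{HNZ} M. V. de Hoop, G. Nakamura and J. Zhai, Unique recovery of piecewise analytic density and stiffness tensor from the elastic-wave Dirichlet-to-Neumann map, arXiv:1803.01091.

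\bibitem[HUV20]{HUV} M. V. de Hoop, G. Uhlmann and A. Vasy, Recovery of material parameters in transversely isotropic media, \emph{Arch. Ration. Mech. Anal.} 235 (2020).

\bibitem[ISSW26]{ISSW} J. Ilmavirta, M. Salo, H. Schl\"uter and D. Windisch, Boundary determination from the anisotropic elastic Dirichlet-to-Neumann map, arXiv:2611.04856.

\bibitem[KLU18]{KLU} Y. Kurylev, M. Lassas and G. Uhlmann, Inverse problems for Lorentzian manifolds and non-linear hyperbolic equations, \emph{Invent. Math.} 212 (2018).

\bibitem[KRS21]{KRS} V. P. Krishnan, Rakesh and S. Senapati, Stability for a formally determined inverse problem for a hyperbolic PDE with space and time dependent coefficients, \emph{SIAM J. Math. Anal.} 53 (2021).

\bibitem[LMOSZ26]{LMOSZ} M. Lassas, S. Ma, L. Oksanen, M. Salo and J. Zhai, Determination of an anisotropic perturbation in elastic inverse scattering, arXiv:2604.27390.

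\bibitem[Ope26]{OAI} OpenAI, Global uniqueness for the smooth isotropic elasticity inverse problem, preprint, 2026, github.com/openai/math.

\bibitem[ORS24]{ORS1} L. Oksanen, Rakesh and M. Salo, Rigidity in the Lorentzian Calder\'on problem with formally determined data, arXiv:2409.18604.

\bibitem[ORS26]{ORS2} L. Oksanen, Rakesh and M. Salo, Semiglobal uniqueness for the Lorentzian Calder\'on problem, arXiv:2608.13116.

\bibitem[Rac00]{Rac} L. V. Rachele, An inverse problem in elastodynamics: uniqueness of the wave speeds in the interior, \emph{J. Differential Equations} 162 (2000).

\bibitem[RS20]{RS} Rakesh and M. Salo, The fixed angle scattering problem and wave equation inverse problems with two measurements, \emph{Inverse Problems} 36 (2020).

\bibitem[SUV18]{SUV} P. Stefanov, G. Uhlmann and A. Vasy, Local recovery of the compressional and shear speeds from the hyperbolic DN map, \emph{Inverse Problems} 34 (2018).

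\end{thebibliography}

\end{document}
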